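\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question}{Question}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bigabs}[1]{\bigl\lvert#1\bigr\rvert}
\newcommand{\bignorm}[1]{\bigl\lVert#1\bigr\rVert}
\newcommand{\term}[1]{{\textit{\textbf{#1}}}}
\newcommand{\cat}{{}^\smallfrown}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\labelenumi}{(\roman{enumi})}

\def\N{\mathbb N}
\def\S{\mathcal S}
\def\T{\mathcal T}
\def\Li{\mathcal L_\infty}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\subs}{Subs}

\begin{document}

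\title{Property $(u)$ and the isomorphic preduals of $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  G.~Godefroy and D.~Li asked in 1989 whether a Banach space which has
  Pe{\l}czy\'nski's property $(u)$, and whose dual is isomorphic to
  $\ell_1$, must be isomorphic to $c_0$. In this note we prove that it
  must. We grade property $(u)$ by the Schreier families $\S_\xi$, and we
  show that for a predual of $\ell_1$ the $\xi$-th grade is equivalent to
  an upper $c_0$ estimate on weakly null trees indexed by $\S_\xi$. More
  generally, a separable Banach space embeds into $c_0$ if and only if it
  has property $(u)$ and its dual has a simultaneous form of the Schur
  property. Finally we show that no single grade of property $(u)$
  characterizes $c_0$ among the preduals of $\ell_1$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we answer a question of G.~Godefroy and D.~Li
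\cite[Question~IV.2]{GL}. We prove that a Banach space which has
Pe{\l}czy\'nski's property $(u)$, and whose dual is isomorphic to $\ell_1$,
is isomorphic to $c_0$. The interest of the question is that each of its
hypotheses is weak. The isomorphic preduals of $\ell_1$ include $C(K)$ for
every infinite countable compact $K$, and also spaces of J.~Bourgain and
F.~Delbaen \cite{BD} which contain no copy of $c_0$. Property $(u)$ is a
form of unconditionality which concerns one weakly Cauchy sequence at a
time, and every reflexive space has it.

The answer was known to be positive under stronger assumptions: when the
predual embeds into a space with an unconditional basis (H.P.~Rosenthal
\cite{Ros}), and when it is an $M$-ideal in its bidual (see
\cite[Chapter~III]{HWW}). In the other direction, S.A.~Argyros,
I.~Gasparis and P.~Motakis \cite{AGM} constructed an asymptotic $c_0$
predual of $\ell_1$ which does not contain $c_0$. They record the question
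as open and present their space as a step towards it. O.~Kurka \cite{Kur}
later proved that the isomorphism class of $c_0$ is not Borel.

Our use of Schreier families follows the work of G.~Androulakis, P.~Dodos, G.~Sirotkin
and V.G.~Troitsky \cite{ADST}. They graded strict singularity by testing it
on the sets of the Schreier families $\S_\xi$. They then proved that the
grades exhaust the property, by comparing the orders of certain
well-founded trees with the order of $\S_\xi$
\cite[Theorem~6.5]{ADST}. We do the same for property $(u)$ and for
embeddability into $c_0$. A separable space which does not contain $\ell_1$
and does not embed into $c_0$ fails a $c_0$ estimate on weakly null trees
indexed by some $\S_\xi$ (Proposition~\ref{exhaust}). Since $\S_\xi$ is
well-founded, this failure can be transferred to trees of functionals by
taking iterated weak$^*$ limits (Proposition~\ref{easy}). If the dual is
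isomorphic to $\ell_1$, then one element of the bidual detects all these
trees at once, and it violates the $\xi$-th grade of property $(u)$. The
last step needs only a property of the dual which we call the simultaneous
Schur property. Our main result, Theorem~\ref{main}, is slightly stronger
than the following statement: a separable Banach space embeds into $c_0$ if
and only if it has property $(u)$ and its dual has the simultaneous Schur
property. The answer to the question of Godefroy and Li is
Corollary~\ref{GLanswer}. It also follows that $c_0$ is the only predual of
$\ell_1$ with the hereditary Dunford--Pettis property
(Corollary~\ref{hdpp}). Finally, we show that no single ordinal $\xi$
suffices for all preduals of $\ell_1$ (Theorem~\ref{sharp}).

The closest earlier work is that of N.J.~Kalton \cite{Kal}, whose tree
criterion for embedding into $c_0$ we use (Theorem~\ref{kalton}). In order
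to recognize duals of subspaces of $c_0$, Kalton also combined an
unconditional finite dimensional decomposition with a tree version of the
Schur property, which provides a functional that is large along some branch
of a tree. With property $(u)$ the choices have to be made in the opposite
order, because an unconditional series becomes available only after the
functional has been fixed. We therefore fix one functional for a whole
subtree, and choose the branch last.

All Banach spaces are real, and $B_X$ is the closed unit ball of $X$. We
identify a finite subset $t$ of $\N$ with its increasing enumeration. Its
length is $\abs{t}$ and its initial segment of length $k$ is $t|k$. If $n$
exceeds every element of $s$, then $s\cat n=s\cup\{n\}$ is called a
successor of $s$. A \term{tree} is a non-empty family $T$ of finite subsets
of $\N$ which is closed under initial segments. It is \term{well-founded}
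if no infinite set has all its finite initial segments in $T$. In that case
each $s\in T$ has a countable ordinal rank, given by
$$
  \rho_T(s)=\sup\bigl\{\rho_T(s\cat n)+1\mid s\cat n\in T\bigr\},
  \qquad \sup\varnothing=0 .
$$

The \term{Schreier families} are due to D.~Alspach and S.A.~Argyros
\cite{AA}. The family $\S_0$ consists of the sets with at most one element.
The non-empty members of $\S_{\xi+1}$ are the unions of $k$ successive
non-empty sets $F_1<\dots<F_k$ from $\S_\xi$ with $k\le\min F_1$. For a
countable limit ordinal $\xi$ one fixes $\xi_n\nearrow\xi$, and a non-empty
set $F$ belongs to $\S_\xi$ when $F\in\S_{\xi_n}$ for some $n\le\min F$.
The empty set belongs to every $\S_\xi$. Throughout, $1\le\xi<\omega_1$,
and $\rho_\xi$ is the rank function of $\S_\xi$. We use the following
facts.

\begin{remark}\label{schreier}
\begin{enumerate}
\item $\S_\xi$ contains the singletons and is closed under subsets. It is
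  spreading: if $\{n_1<\dots<n_k\}\in\S_\xi$ and $p_i\ge n_i$ with
  $p_1<\dots<p_k$, then $\{p_1,\dots,p_k\}\in\S_\xi$.
\item If $\xi<\zeta$, then there is $n$ such that every $F\in\S_\xi$ with
  $\min F\ge n$ belongs to $\S_\zeta$.
\item $\S_\xi$ is a well-founded tree and $\rho_\xi(\varnothing)\ge\xi$.
\item If $s\in\S_\xi$ and $\alpha<\rho_\xi(s)$, then $s\cat n\in\S_\xi$ and
  $\rho_\xi(s\cat n)\ge\alpha$ for all sufficiently large $n$.
\end{enumerate}
\end{remark}

For (i)--(iii) see \cite{AA,ADST}. In (iv), one such $n$ exists by the
definition of the rank. Every larger $n$ works too, since by spreading we
may shift the extensions of $s\cat n$ to the right.

\section{Classes of spaces with property $(u)$}

For a finite or infinite sequence $(y_k)$ in a Banach space $X$ put
$$
  \bignorm{(y_k)}_w=\sup_{f\in B_{X^*}}\sum_k\abs{f(y_k)} .
$$
Recall that $X$ has \term{property $(u)$} if for every weakly Cauchy
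sequence $(x_n)$ in $X$ there is a sequence $(y_k)$ in $X$ such that
$\norm{(y_k)}_w<\infty$ and $x_n-\sum_{k\le n}y_k\to0$ weakly. This
property was introduced by A.~Pe{\l}czy\'nski \cite{Pel}. It passes to
subspaces, and every space with an unconditional basis has it
\cite[Section~1.c]{LT}. In particular every subspace of $c_0$ has it.

For a sequence $(z_n)$ in $X$ define
$$
  \var_\xi(z_n)=\sup\Bigl\{\bignorm{(z_{p_k}-z_{p_{k-1}})_{k=2}^l}_w
  \Bigm| \{p_1<\dots<p_l\}\in\S_\xi\Bigr\}.
$$

\begin{definition}
  A Banach space $X$ has \term{property $(u_\xi)$} if for every weakly
  Cauchy sequence $(x_n)$ in $X$ there is a sequence $(z_n)$ in $X$ such
  that $\var_\xi(z_n)<\infty$ and $x_n-z_n\to0$ weakly.
\end{definition}

For $\xi=1$, conditions of this kind occur in the work of R.~Haydon,
E.~Odell and H.P.~Rosenthal on Baire-1 functions \cite{HOR}.

\begin{proposition}\label{grades}
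  Let $X$ be a Banach space and $1\le\xi<\zeta<\omega_1$.
  \begin{enumerate}
  \item If $X$ has property $(u)$, then it has property $(u_\xi)$.
  \item If $X$ has property $(u_\zeta)$, then it has property $(u_\xi)$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  (i) If $z_n=\sum_{k\le n}y_k$, then $\var_\xi(z_n)\le\norm{(y_k)}_w$.

  (ii) By Remark~\ref{schreier}(i) and (ii) there is $N$ such that
  $F+N\in\S_\zeta$ whenever $F\in\S_\xi$. Thus
  $\var_\xi(z_{n+N})\le\var_\zeta(z_n)$, and $z_{n+N}-z_n\to0$ weakly if
  $(z_n)$ is weakly Cauchy.
\end{proof}

\section{Trees of vectors and trees of functionals}

We call $s\in\S_\xi$ \term{terminal} if it has no successor in $\S_\xi$,
that is, if $\rho_\xi(s)=0$. A tree $\T\subseteq\S_\xi$ is \term{full} if
the set
$$N_\T(s)=\{n\mid s\cat n\in\T\}$$
is infinite for every non-terminal $s\in\T$. For instance, the members of
$\S_\xi$ contained in a given infinite set form a full tree. Suppose that
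$\T$ is full, and that an infinite set $N_s\subseteq N_\T(s)$ is chosen for
every non-terminal $s\in\T$. The nodes which can be reached from
$\varnothing$ by steps $s\mapsto s\cat n$ with $n\in N_s$ again form a full
tree. We say that it is obtained by \term{pruning}.

Let $\T$ be a full tree and $X$ a Banach space. A family
$(x_t)_{t\in\T\setminus\{\varnothing\}}$ in $X$ is \term{weakly null} if
$x_{s\cat n}\to0$ weakly along $N_\T(s)$ for every non-terminal $s\in\T$. A
family $(f_t)_{t\in\T}$ in $X^*$ is \term{weak$^*$ continuous} if
$f_{s\cat n}\to f_s$ weak$^*$ along $N_\T(s)$ for every such $s$. Both
properties survive pruning.

\begin{definition}
  Let $X$ be a Banach space.
  \begin{enumerate}
  \item $X$ has \term{property $(c_\xi)$} if there is $C<\infty$ such that,
    for every full tree $\T\subseteq\S_\xi$ and every weakly null family
    $(x_t)$ in $B_X$ indexed by $\T\setminus\{\varnothing\}$, some terminal
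    $t\in\T$ satisfies
    $$\bignorm{(x_{t|k})_{k=1}^{\abs{t}}}_w\le C.$$
  \item $X$ has \term{property $(d_\xi)$} if there is $C<\infty$ such that,
    for every full tree $\T\subseteq\S_\xi$ and every weak$^*$ continuous
    family $(f_t)_{t\in\T}$ in $B_{X^*}$, some terminal $t\in\T$ satisfies
    $$\sum_{k=1}^{\abs{t}}\bignorm{f_{t|k}-f_{t|(k-1)}}\le C.$$
  \end{enumerate}
\end{definition}

These are transfinite forms of being asymptotic $c_0$ and of having
summable Szlenk index; see \cite{GKL,Cau} for related notions. The duality
argument in part (i) below is standard in the theory of the Szlenk index
(compare \cite{AJO}). Part (ii) is a Schreier analogue of a theorem of
H.~Knaust and E.~Odell \cite{KO}.

\begin{proposition}\label{easy}
  Let $X$ be a separable Banach space.
  \begin{enumerate}
  \item If $X$ has property $(d_\xi)$, then it has property $(c_\xi)$.
  \item If $X$ has property $(c_\xi)$, then it has property $(u_\xi)$.
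  \end{enumerate}
\end{proposition}

\begin{proof}
  (i) Let $C$ be a constant for $(d_\xi)$. Suppose that $(x_t)$ is a weakly
  null family in $B_X$ on a full tree $\T$, and that for every terminal
  $t\in\T$ there is $f_t\in B_{X^*}$ with
  \begin{equation}\label{big}
    \sum_{k=1}^{\abs{t}}\abs{f_t(x_{t|k})}>C+2 .
  \end{equation}
  We define $f_s$ for non-terminal $s\in\T$ by recursion on $\rho_\xi(s)$.
  The functionals $f_{s\cat n}$, $n\in N_\T(s)$, have already been defined,
  and $B_{X^*}$ is weak$^*$ sequentially compact. So they converge weak$^*$
  along some infinite set $N_s$, and we let $f_s$ be the limit. After
  removing finitely many elements from $N_s$, we may assume that every
  $t=s\cat n$ with $n\in N_s$ satisfies
  $$
    \abs{f_s(x_t)}\le2^{-\abs{t}}\quad\text{and}\quad
    \bigabs{(f_t-f_s)(x_{s|k})}\le4^{-\abs{t}}\quad(1\le k\le\abs{s}).
  $$
  On the pruned tree the family $(f_t)$ is weak$^*$ continuous. Hence there
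  is a terminal $t$ in that tree with $\sum_k\norm{g_k}\le C$, where
  $g_k=f_{t|k}-f_{t|(k-1)}$. Since
  $$
    f_t(x_{t|k})=f_{t|(k-1)}(x_{t|k})+g_k(x_{t|k})
    +\sum_{j=k+1}^{\abs{t}}g_j(x_{t|k}),
  $$
  we obtain
  $$
    \sum_k\abs{f_t(x_{t|k})}\le\sum_k2^{-k}+C+\sum_j(j-1)4^{-j}\le C+2 .
  $$
  This contradicts \eqref{big}. Thus $(c_\xi)$ holds with constant $C+2$.

  (ii) Let $C$ be a constant for $(c_\xi)$ and let $(x_n)$ be weakly
  Cauchy. We may assume that $\norm{x_n}\le\frac12$. For an infinite set
  $N=\{n_1<n_2<\cdots\}$, let $l(N)$ be the largest $l$ such that
  $\{n_1,n_3,\dots,n_{2l-1}\}\in\S_\xi$. Call $N$ good if
  $$\bignorm{(x_{n_{2i}}-x_{n_{2i-1}})_{i=1}^{l(N)}}_w\le C.$$
  Whether $N$ is good is decided by a finite initial segment of $N$. By the
  Galvin--Prikry theorem \cite[Theorem~19.11]{Kec}, there is
  $M=\{m_1<m_2<\cdots\}$ such that either all or none of the infinite
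  subsets of $M$ are good.

  Let $\T$ be the full tree of all $t\in\S_\xi$ contained in
  $\{m_1,m_3,m_5,\dots\}$. If $\max t=m_{2j-1}$, put
  $y_t=x_{m_{2j}}-x_{m_{2j-1}}$. This is a weakly null family in $B_X$, so
  $\norm{(y_{t|k})_k}_w\le C$ for some terminal $t\in\T$. Take an infinite
  set $N\subseteq M$ which begins with the elements of $t$, each followed
  by the next element of $M$. Then $l(N)=\abs{t}$, so $N$ is good.
  Therefore all infinite subsets of $M$ are good.

  Now let $F=\{n_1<\dots<n_l\}\in\S_\xi$ be contained in $M$. Extend $F$ to
  an infinite subset of $M$ by adding larger elements. Since
  $\{n_i\mid i\text{ odd}\}\in\S_\xi$, the differences
  $x_{n_{i+1}}-x_{n_i}$ with $i<l$ odd form a sequence whose
  $\norm{\cdot}_w$-norm is at most $C$. Applying this to
  $F\setminus\{n_1\}$ gives the same bound for even $i$. Put $z_j=x_{m_j}$.
  As $\S_\xi$ is spreading, $\var_\xi(z_j)\le2C$. Also $x_j-z_j\to0$
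  weakly.
\end{proof}

\begin{example}
  \textit{The asymptotic $c_0$ predual of $\ell_1$ constructed in
  \cite{AGM} has property $(u_1)$.}

  Indeed, consider a weakly null family in its unit ball on a full subtree
  of $\S_1$, and fix a node $\{n\}$ of the tree. The terminal nodes which
  extend $\{n\}$ have length $n$. We can choose one along which the last
  $n-1$ vectors are a small perturbation of a block sequence supported as
  far out as we please. Since the space is asymptotic $c_0$, it follows
  that it has $(c_1)$, and Proposition~\ref{easy}(ii) applies.
\end{example}

We next show that the properties $(c_\xi)$ together force an embedding into
$c_0$. We use the following criterion.

\begin{theorem}[\cite{Kal}]\label{kalton}
  Let $X$ be a separable Banach space which does not contain $\ell_1$.
  Suppose that there is $C<\infty$ with the following property. Whenever
  $(x_t)$ is a family in $B_X$, indexed by all non-empty finite subsets of
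  $\N$, such that $x_{s\cat n}\to0$ weakly for every finite $s$, there are
  $n_1<n_2<\cdots$ with
  $\norm{(x_{\{n_1,\dots,n_k\}})_{k=1}^\infty}_w\le C$. Then $X$ is
  isomorphic to a subspace of $c_0$.
\end{theorem}

\begin{proposition}\label{exhaust}
  Let $X$ be a separable Banach space which does not contain $\ell_1$. If
  $X$ has property $(c_\xi)$ for every $1\le\xi<\omega_1$, then $X$ is
  isomorphic to a subspace of $c_0$.
\end{proposition}

\begin{proof}
  Suppose that $X$ does not embed into $c_0$. For each $m\in\N$, let
  $(x_t^m)$ be a family which shows that the hypothesis of
  Theorem~\ref{kalton} fails for $C=m$. Then
  $$
    T_m=\Bigl\{t\Bigm|\bignorm{(x^m_{t|k})_{k=1}^{\abs{t}}}_w\le m\Bigr\}
  $$
  is a well-founded tree. Choose a countable ordinal $\xi$ with
  $\xi>\rho_{T_m}(\varnothing)$ for all $m$. Let $\T_m$ consist of those
  $t\in\S_\xi$ such that every initial segment $s$ of $t$, including $t$,
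  satisfies
  $$
    s\notin T_m\quad\text{or}\quad\rho_{T_m}(s)<\rho_\xi(s).
  $$
  By Remark~\ref{schreier}(iii), $\varnothing\in\T_m$.

  We claim that $\T_m$ is full. Let $s\in\T_m$ be non-terminal. If
  $s\notin T_m$, then all the infinitely many successors of $s$ in $\S_\xi$
  belong to $\T_m$. If $s\in T_m$, then by Remark~\ref{schreier}(iv) we
  have $s\cat n\in\S_\xi$ and $\rho_\xi(s\cat n)\ge\rho_{T_m}(s)$ for all
  large $n$. Since $\rho_{T_m}(s)>\rho_{T_m}(s\cat n)$ whenever
  $s\cat n\in T_m$, these successors belong to $\T_m$.

  A terminal $t\in\T_m$ has $\rho_\xi(t)=0$, and so $t\notin T_m$. Thus the
  restriction of $(x^m_t)$ to $\T_m$ shows that $(c_\xi)$ does not hold
  with constant $m$. Since $m$ is arbitrary, $X$ fails $(c_\xi)$.
\end{proof}

\section{Subspaces of $c_0$}

A sequence is $\delta$-separated if any two of its terms are at distance at
least $\delta$.

\begin{definition}
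  A Banach space $Z$ has the \term{simultaneous Schur property} if, for
  every $\delta>0$ and every countable family of $\delta$-separated
  sequences $(z^i_n)_{n=1}^\infty$ in $B_Z$, there is $z^*\in Z^*$ such
  that
  $$\inf_i\,\limsup_{n\to\infty}\,\abs{z^*(z^i_n)}>0.$$
\end{definition}

This property is invariant under isomorphisms, and by the Hahn--Banach
theorem it passes to subspaces. It implies the Schur property, because a
weakly null sequence which is not norm null has a separated subsequence.
The next proof is a variant of the classical gliding hump argument.

\begin{proposition}\label{schur}
  If $Y$ is a subspace of $c_0$, then $Y^*$ has the simultaneous Schur
  property. In particular, $\ell_1$ has this property.
\end{proposition}

\begin{proof}
  First let $(f_n)$ be a single $\delta$-separated sequence in $B_{Y^*}$.
  We claim that, after passing to a subsequence, there is a weakly null
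  sequence $(y_n)$ in $B_Y$ with $f_n(y_n)\ge\delta/6$ for all $n$. Indeed,
  we may assume that $f_n\to f$ weak$^*$ and that
  $\norm{f_n-f}\ge\delta/2$. Choose $x_n\in B_Y$ with
  $(f_n-f)(x_n)\ge2\delta/5$. Passing to a further subsequence, we may
  assume that $(x_n)$ is weakly Cauchy and that $(f_n-f)(x_{n-1})\to0$.
  Then $y_n=\frac12(x_n-x_{n-1})$ is weakly null, and
  $\liminf_nf_n(y_n)\ge\delta/5$. This proves the claim.

  Now let countably many $\delta$-separated sequences $(f^i_n)_n$ in
  $B_{Y^*}$ be given. Pass to subsequences and choose $(y^i_n)_n$ as in the
  claim. Fix a sequence $(i_k)$ in which every index $i$ occurs infinitely
  often. Since each $(y^i_n)_n$ is weakly null in $c_0$, we can choose
  recursively integers $n_1<n_2<\cdots$ and successive finite intervals
  $I_1<I_2<\cdots$ such that $h_k=f^{i_k}_{n_k}$ and $w_k=y^{i_k}_{n_k}$
  satisfy
  $$
    \abs{w_k(l)}\le2^{-k}\quad(l\notin I_k),\qquad
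    \abs{h_j(w_k)}\le2^{-k}\delta/12\quad(j<k).
  $$
  The first inequality gives $\sum_k\abs{w_k(l)}\le2$ for every coordinate
  $l$, so $\norm{(w_k)}_w\le2$. As $h_k(w_k)\ge\delta/6$, we can choose
  signs $\varepsilon_k=\pm1$ one after another so that
  $$
    \Bigl\lvert h_k\Bigl(\sum_{j\le k}\varepsilon_jw_j\Bigr)\Bigr\rvert
    \ge\delta/6\quad\text{for all }k.
  $$
  The series $\sum_j\varepsilon_jw_j$ converges weak$^*$ to some
  $y^{**}\in Y^{**}$, and $\abs{y^{**}(h_k)}\ge\delta/6-\delta/12$ for all
  $k$. Hence $\limsup_n\abs{y^{**}(f^i_n)}\ge\delta/12$ for every $i$.
\end{proof}

\begin{theorem}\label{main}
  Let $X$ be a separable Banach space such that $X^*$ has the simultaneous
  Schur property. Then for every $1\le\xi<\omega_1$ the properties
  $(u_\xi)$, $(c_\xi)$ and $(d_\xi)$ are equivalent for $X$. Moreover, the
  following are equivalent.
  \begin{enumerate}
  \item $X$ is isomorphic to a subspace of $c_0$.
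  \item $X$ has property $(u)$.
  \item $X$ has property $(u_\xi)$ for every $1\le\xi<\omega_1$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  The dual of a space containing $\ell_1$ contains $L_1[0,1]$
  \cite{Pel2,Hag}, and so it fails the Schur property. Thus $X$ does not
  contain $\ell_1$. By the theorem of E.~Odell and H.P.~Rosenthal
  \cite{OR}, every element of $X^{**}$ is therefore the weak$^*$ limit of a
  sequence in $X$.

  In view of Proposition~\ref{easy}, the first assertion follows once we
  show that $(u_\xi)$ implies $(d_\xi)$. Suppose that $X$ has $(u_\xi)$ and
  fails $(d_\xi)$. For every $m\in\N$ there are a full tree
  $\T_m\subseteq\S_\xi$ and a weak$^*$ continuous family
  $(f^m_t)_{t\in\T_m}$ in $B_{X^*}$ such that, writing
  $g^m_{s\cat n}=f^m_{s\cat n}-f^m_s$, we have
  \begin{equation}\label{long}
    \sum_{k=1}^{\abs{t}}\norm{g^m_{t|k}}>m
    \quad\text{for every terminal }t\in\T_m .
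  \end{equation}

  \textit{Claim:} There is $x^{**}\in X^{**}$ such that, after pruning each
  $\T_m$,
  \begin{equation}\label{detect}
    \norm{g^m_t}\le\abs{x^{**}(g^m_t)}+2^{-\abs{t}}
    \quad\text{for all }m\text{ and all non-empty }t\in\T_m .
  \end{equation}

  Consider the pairs $(m,s)$ with $s\in\T_m$ non-terminal. If
  $\norm{g^m_{s\cat n}}\le2^{-\abs{s}-1}$ for infinitely many
  $n\in N_{\T_m}(s)$, we keep only those $n$. For the corresponding nodes
  \eqref{detect} holds whatever $x^{**}$ is. For each of the remaining
  pairs, the functionals
  $$h^{m,s}_n=g^m_{s\cat n}\big/\norm{g^m_{s\cat n}}$$
  are defined for all large $n\in N_{\T_m}(s)$, and they form a normalized
  weak$^*$ null sequence. By the weak$^*$ lower semicontinuity of the norm,
  $\liminf_n\norm{h^{m,s}_n-h^{m,s}_k}\ge1$ for each fixed $k$. So this
  sequence has a $\frac12$-separated subsequence. There are only countably
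  many pairs $(m,s)$. By the simultaneous Schur property and scaling, there
  is $x^{**}\in X^{**}$ such that, for each remaining pair,
  $\abs{x^{**}(h^{m,s}_n)}\ge1$ for infinitely many $n$. Keeping only those
  $n$ proves the claim. Note that \eqref{long} still holds after the
  pruning.

  Since $x^{**}$ is the weak$^*$ limit of a sequence in $X$, property
  $(u_\xi)$ provides a sequence $(z_p)$ in $X$ such that
  $$
    z_p\to x^{**}\ \text{weak}^*\qquad\text{and}\qquad
    K:=\var_\xi(z_p)<\infty .
  $$
  Fix $m>K+2\norm{x^{**}}+5$, and drop the superscript $m$.

  Starting from $t_0=\varnothing$, we choose nodes $t_1,t_2,\dots$ of
  $\T_m$ and integers $p_1<p_2<\cdots$. Suppose that $t_{k-1}$ is not
  terminal and that $p_1,\dots,p_{k-1}$ have been chosen. By weak$^*$
  continuity, $t_{k-1}$ has a successor $t_k\in\T_m$ with
  \begin{equation}\label{small}
    \abs{g_{t_k}(z_{p_j})}\le4^{-k}\quad\text{for all }j<k .
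  \end{equation}
  Next choose $p_k\ge\max t_k$, larger than the previous $p_j$, such that
  \begin{equation}\label{close}
    \bigabs{f_{t_k}(z_{p_k})-x^{**}(f_{t_k})}\le2^{-k}.
  \end{equation}
  As $\S_\xi$ is well-founded, the process stops at a terminal node
  $t=t_l$. As $\S_\xi$ is spreading, $\{p_1,\dots,p_l\}\in\S_\xi$.

  We have $f_t=f_{t_k}+\sum_{j=k+1}^lg_{t_j}$. Hence \eqref{small} and
  \eqref{close} give
  $$
    \bigabs{f_t(z_{p_k})-x^{**}(f_{t_k})}
    \le2^{-k}+\sum_{j>k}4^{-j}\le2^{1-k}\qquad(1\le k\le l).
  $$
  Since $g_{t_k}=f_{t_k}-f_{t_{k-1}}$ and $f_t\in B_{X^*}$, it follows that
  $$
    \sum_{k=2}^l\abs{x^{**}(g_{t_k})}
    \le\sum_{k=2}^l\bigabs{f_t(z_{p_k}-z_{p_{k-1}})}+2\sum_{k=1}^l2^{1-k}
    \le K+4 .
  $$
  Also $\abs{x^{**}(g_{t_1})}\le2\norm{x^{**}}$. Together with \eqref{long}
  and \eqref{detect}, this yields
  $$
    m<\sum_{k=1}^l\norm{g_{t_k}}\le2\norm{x^{**}}+K+4+1,
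  $$
  contrary to the choice of $m$. This proves the first assertion.

  For the ``moreover'' statement, (i) implies (ii) because subspaces of
  $c_0$ have property $(u)$, and (ii) implies (iii) by
  Proposition~\ref{grades}(i). If (iii) holds, then by the first assertion
  $X$ has $(c_\xi)$ for every $\xi$. Proposition~\ref{exhaust} then
  gives~(i).
\end{proof}

Combining Theorem~\ref{main} with Proposition~\ref{schur}, we obtain a
characterization of the subspaces of $c_0$.

\begin{corollary}\label{char}
  A separable Banach space is isomorphic to a subspace of $c_0$ if and only
  if it has property $(u)$ and its dual has the simultaneous Schur
  property.
\end{corollary}

\section{Applications of Theorem~\ref{main}}

\subsection{}
We begin with the question of Godefroy and Li. Recall that a Banach space
is an \term{$\Li$-space} if there is $\lambda<\infty$ such that each finite
dimensional subspace lies in a finite dimensional subspace which is
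$\lambda$-isomorphic to some $\ell_\infty^k$. A space whose dual is
isomorphic to $\ell_1$ is an $\Li$-space \cite{LR}. By a theorem of
W.B.~Johnson and M.~Zippin \cite{JZ}, an infinite dimensional
$\Li$-subspace of $c_0$ is isomorphic to $c_0$.

\begin{corollary}\label{GLanswer}
  If $X^*$ is isomorphic to $\ell_1$ and $X$ has property $(u)$, then $X$
  is isomorphic to $c_0$.
\end{corollary}

\begin{proof}
  The space $X$ is separable, and $X^*$ has the simultaneous Schur property
  by Proposition~\ref{schur}. By Theorem~\ref{main}, $X$ embeds into $c_0$.
  Since $X$ is an $\Li$-space, it is isomorphic to $c_0$.
\end{proof}

\subsection{}
A Banach space has the hereditary Dunford--Pettis property if and only if
each of its normalized weakly null sequences has a subsequence equivalent
to the unit vector basis of $c_0$ \cite{Cem}. Knaust and Odell \cite{KO}
proved that every such space has property $(u)$. This gives the following.

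\begin{corollary}\label{hdpp}
  Suppose that $X^*$ is isomorphic to $\ell_1$, and that every normalized
  weakly null sequence in $X$ has a subsequence equivalent to the unit
  vector basis of $c_0$. Then $X$ is isomorphic to $c_0$.
\end{corollary}

J.~Hagler \cite{Hag2} constructed a separable space with this subsequence
property whose dual is non-separable and has the Schur property. His space
has property $(u)$ and does not embed into $c_0$. So the ordinary Schur
property is not enough in Corollary~\ref{char}.

\subsection{}
The simultaneous Schur property passes to subspaces. Hence a space with
property $(u)$ embeds into $c_0$ as soon as its dual embeds into $\ell_1$.
This applies to all quotients of preduals of $\ell_1$. In particular, if
$K$ is a countable compact space, then a quotient of $C(K)$ has property
$(u)$ if and only if it embeds into $c_0$.

\subsection{}
Corollary~\ref{GLanswer} also has a form for spaces which need not be
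separable.

\begin{corollary}
  Let $X$ be an $\Li$-space which does not contain $\ell_1$. Then $X$ has
  property $(u)$ if and only if every separable subspace of $X$ embeds into
  $c_0$.
\end{corollary}

\begin{proof}
  We may assume that $X$ is infinite dimensional. Suppose that $X$ has
  $(u)$. Every separable subspace of $X$ lies in a separable infinite
  dimensional $\Li$-subspace $Y$. A separable infinite dimensional
  $\Li$-space which does not contain $\ell_1$ has dual isomorphic to
  $\ell_1$ \cite{Hag,LS}. Since $Y$ inherits $(u)$, it is isomorphic to
  $c_0$. The converse holds because each weakly Cauchy sequence lies in a
  separable subspace.
\end{proof}

\section{Preduals of $\ell_1$ with property $(u_\xi)$}

By Theorem~\ref{main}, every predual of $\ell_1$ which is not isomorphic to
$c_0$ fails $(u_\xi)$ for some $\xi$. We now use Descriptive Set Theory to
show that this ordinal cannot be bounded independently of the space.

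\begin{theorem}\label{sharp}
  For every $1\le\xi<\omega_1$ there is a Banach space with property
  $(u_\xi)$ whose dual is isomorphic to $\ell_1$ and which is not
  isomorphic to $c_0$.
\end{theorem}

We first recall the facts that the proof requires.
\medskip

\noindent\textit{The space of subspaces.} Let $E=C(2^{\N})$, and let
$\subs(E)$ be the standard Borel space of its closed infinite dimensional
subspaces, with the Effros--Borel structure. There are Borel maps
$S_l\colon\subs(E)\to E$, $l\in\N$, such that $\{S_l(Y)\mid l\in\N\}$ is a
dense subset of the unit sphere of $Y$ for every $Y$; see
\cite[Section~6]{ADST}. The spaces with separable dual form a coanalytic
subset of $\subs(E)$, and the set $\langle c_0\rangle$ of spaces isomorphic
to $c_0$ is analytic \cite{Bos}.

\begin{theorem}[\cite{Kur}]\label{kurka}
  The set $\langle c_0\rangle$ is not Borel.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{sharp}]
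  Let $\mathcal C$ be the set of all $Y\in\subs(E)$ which are $\Li$-spaces,
  have separable dual, and have property $(d_\xi)$.

  \textit{Claim:} $\mathcal C$ is coanalytic.

  By the usual perturbation argument, $Y$ is an $\Li$-space if and only if
  there is $\lambda\in\N$ with the following property. For every $n$ there
  are finitely many rational linear combinations $y_1,\dots,y_k$ of the
  vectors $S_l(Y)$ which are $\lambda$-equivalent to the unit vector basis
  of $\ell_\infty^k$, and whose span is at distance less than $1/n$ from
  each of $S_1(Y),\dots,S_n(Y)$. This is a Borel condition on $Y$.

  It remains to consider $(d_\xi)$. Give $B_{E^*}$ the weak$^*$ topology.
  For $m\in\N$, let $A_m$ be the set of triples
  $$
    \bigl(Y,\T,(\varphi_t)\bigr)\in
    \subs(E)\times2^{\S_\xi}\times(B_{E^*})^{\S_\xi}
  $$
  such that $\T$ is a full tree and the following two conditions hold.
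  \begin{enumerate}
  \item For every non-terminal $s\in\T$ and every $l$, we have
    $\varphi_{s\cat n}\bigl(S_l(Y)\bigr)\to\varphi_s\bigl(S_l(Y)\bigr)$
    along $N_\T(s)$.
  \item For every terminal $t\in\T$,
    $$
      \sum_{k=1}^{\abs{t}}\sup_l
      \bigabs{(\varphi_{t|k}-\varphi_{t|(k-1)})\bigl(S_l(Y)\bigr)}>m .
    $$
  \end{enumerate}
  Evaluation is continuous on $B_{E^*}\times E$, so $A_m$ is Borel. By the
  Hahn--Banach theorem, its projection to $\subs(E)$ is exactly the set of
  spaces for which $(d_\xi)$ does not hold with constant $m$. The spaces
  which fail $(d_\xi)$ form the intersection of these countably many
  analytic sets, which is analytic. This proves the claim.

  By Proposition~\ref{schur} and Theorem~\ref{main},
  $\langle c_0\rangle\subseteq\mathcal C$. If the two sets were equal, then
  $\langle c_0\rangle$ would be both analytic and coanalytic. It would then
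  be Borel by Souslin's theorem \cite[Theorem~14.11]{Kec}, contrary to
  Theorem~\ref{kurka}. So there is $Y\in\mathcal C$ which is not isomorphic
  to $c_0$. An infinite dimensional $\Li$-space with separable dual has
  dual isomorphic to $\ell_1$ \cite{LS}, and $Y$ has property $(u_\xi)$ by
  Proposition~\ref{easy}.
\end{proof}

Thus the classes of preduals of $\ell_1$ with property $(u_\xi)$ decrease
with $\xi$, they do not stabilize at any countable ordinal, and their
intersection is the isomorphism class of $c_0$. The trace class contains
$\ell_2$, so our argument does not apply to the non-commutative form of the
problem.

\begin{question}
  Suppose that $X$ has property $(u)$ and that $X^*$ is isomorphic to the
  space of trace class operators on $\ell_2$. Must $X$ be isomorphic to the
  space of compact operators on $\ell_2$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AA} D.~Alspach and S.A.~Argyros, \emph{Complexity of weakly null
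sequences}, Dissertationes Math. \textbf{321} (1992).

\bibitem{AJO} D.~Alspach, R.~Judd and E.~Odell, \emph{The Szlenk index and
local $\ell_1$-indices}, Positivity \textbf{9} (2005), 1--44.

\bibitem{ADST} G.~Androulakis, P.~Dodos, G.~Sirotkin and V.G.~Troitsky,
\emph{Classes of strictly singular operators and their products}, Israel J.
Math. \textbf{169} (2009), 221--250; arXiv:math/0609039.

\bibitem{AGM} S.A.~Argyros, I.~Gasparis and P.~Motakis, \emph{On the
structure of separable $\Li$-spaces}, Mathematika \textbf{62} (2016),
685--700; arXiv:1504.08223.

\bibitem{Bos} B.~Bossard, \emph{A coding of separable Banach spaces.
Analytic and coanalytic families of Banach spaces}, Fund. Math.
\textbf{172} (2002), 117--152.

\bibitem{BD} J.~Bourgain and F.~Delbaen, \emph{A class of special $\Li$
spaces}, Acta Math. \textbf{145} (1980), 155--176.

\bibitem{Cau} R.M.~Causey, \emph{Concerning $q$-summable Szlenk index},
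Illinois J. Math. \textbf{62} (2018), 381--426.

\bibitem{Cem} P.~Cembranos, \emph{The hereditary Dunford--Pettis property
on $C(K,E)$}, Illinois J. Math. \textbf{31} (1987), 365--373.

\bibitem{GKL} G.~Godefroy, N.J.~Kalton and G.~Lancien, \emph{Szlenk indices
and uniform homeomorphisms}, Trans. Amer. Math. Soc. \textbf{353} (2001),
3895--3918.

\bibitem{GL} G.~Godefroy and D.~Li, \emph{Banach spaces which are
$M$-ideals in their bidual have property $(u)$}, Ann. Inst. Fourier
(Grenoble) \textbf{39} (1989), 361--371.

\bibitem{Hag} J.~Hagler, \emph{Some more Banach spaces which contain
$\ell^1$}, Studia Math. \textbf{46} (1973), 35--42.

\bibitem{Hag2} J.~Hagler, \emph{A counterexample to several questions about
Banach spaces}, Studia Math. \textbf{60} (1977), 289--308.

\bibitem{HWW} P.~Harmand, D.~Werner and W.~Werner, \emph{$M$-ideals in
Banach spaces and Banach algebras}, Lecture Notes in Math. 1547, Springer,
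1993.

\bibitem{HOR} R.~Haydon, E.~Odell and H.P.~Rosenthal, \emph{On certain
classes of Baire-1 functions with applications to Banach space theory},
Lecture Notes in Math. 1470, Springer, 1991, 1--35.

\bibitem{JZ} W.B.~Johnson and M.~Zippin, \emph{On subspaces of quotients of
$(\sum G_n)_{\ell_p}$ and $(\sum G_n)_{c_0}$}, Israel J. Math. \textbf{13}
(1972), 311--316.

\bibitem{Kal} N.J.~Kalton, \emph{On subspaces of $c_0$ and extension of
operators into $C(K)$-spaces}, Q. J. Math. \textbf{52} (2001), 313--328.

\bibitem{Kec} A.S.~Kechris, \emph{Classical descriptive set theory},
Graduate Texts in Math. 156, Springer, 1995.

\bibitem{KO} H.~Knaust and E.~Odell, \emph{On $c_0$ sequences in Banach
spaces}, Israel J. Math. \textbf{67} (1989), 153--169.

\bibitem{Kur} O.~Kurka, \emph{The isomorphism class of $c_0$ is not Borel},
Israel J. Math. \textbf{231} (2019), 243--268.

\bibitem{LS} D.R.~Lewis and C.~Stegall, \emph{Banach spaces whose duals are
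isomorphic to $\ell_1(\Gamma)$}, J. Funct. Anal. \textbf{12} (1973),
177--187.

\bibitem{LR} J.~Lindenstrauss and H.P.~Rosenthal, \emph{The $\mathcal L_p$
spaces}, Israel J. Math. \textbf{7} (1969), 325--349.

\bibitem{LT} J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach
spaces II}, Springer, 1979.

\bibitem{OR} E.~Odell and H.P.~Rosenthal, \emph{A double-dual
characterization of separable Banach spaces containing $\ell^1$}, Israel J.
Math. \textbf{20} (1975), 375--384.

\bibitem{Pel} A.~Pe{\l}czy\'nski, \emph{A connection between weakly
unconditional convergence and weakly completeness of Banach spaces}, Bull.
Acad. Polon. Sci. \textbf{6} (1958), 251--253.

\bibitem{Pel2} A.~Pe{\l}czy\'nski, \emph{On Banach spaces containing
$L_1(\mu)$}, Studia Math. \textbf{30} (1968), 231--246.

\bibitem{Ros} H.P.~Rosenthal, \emph{A characterization of $c_0$ and some
remarks concerning the Grothendieck property}, Longhorn Notes, University
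of Texas Functional Analysis Seminar (1982--83), 95--108.

\end{thebibliography}

\end{document}
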